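# No intermediate phase for the contact process in a random environment in dimensions two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bramson, Durrett and Schonmann (1991) showed that the contact process in a random environment on $\mathbb Z$ can survive without growing linearly. They conjectured that no such intermediate phase exists for $d\ge2$. We prove this for i.i.d. environments with symmetric rates bounded above and below, and for percolation clusters. Throughout the interior of the survival region, the process grows linearly, satisfies complete convergence, and survives in a two-dimensional slab.

## 1. Introduction

Let $d\ge 2$. An *environment* on $\mathbb Z^d$ consists of three independent families:

- i.i.d. recovery rates $\mu_x$;
- i.i.d. infection rates $\lambda_e$ on the unoriented nearest-neighbour edges;
- a Bernoulli site or bond percolation with parameter $p\in(0,1]$. In the site case, an edge is open when both its ends are.

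The rates lie in a compact subset of $(0,\infty)$. An infected site $x$ recovers at rate $\mu_x$, and infects a neighbour $y$ at rate $\lambda_{xy}$ if $xy$ is open. Write $\xi^A_t$ for the process started from $A$. The law $Q$ of the environment *survives* if $\xi^{\{0\}}$ survives with positive annealed probability.

### Previous results

For constant rates, Bezuidenhout and Grimmett [BG] proved that survival implies a block condition, and hence linear growth and complete convergence. Their proof needs both translation invariance and the Markov property. In a random environment the quenched law lacks the first and the annealed law lacks the second.

Bramson, Durrett and Schonmann [BDS] found a phase of survival with sublinear growth in $d=1$, and conjectured that it is absent for $d\ge2$. To our knowledge, the best results since then are the following.

- Garet and Marchand [GM] proved linear growth, a shape theorem and complete convergence on $\mathbb Z^d$ when *every* infection rate exceeds the homogeneous critical value. They call the passage from survival to linear growth "undoubtedly the hardest" part of the problem.
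- Chen and Yao [CY] proved complete convergence in a *half-space*. Yao [Y] explains why their method fails on $\mathbb Z^d$. He leaves open complete convergence there, and the equality of the whole-space and half-space critical values.
- On the percolation cluster, Bertacchi, Lanchier and Zucca [BLZ] gave sufficient conditions for survival of a host–symbiont contact process, by restricting it to a path or a tube.

### The result

The *$\varepsilon$-improvement* of $Q$ is defined in two steps. First, independently with probability $\varepsilon$, replace each $\mu_x$ by its essential infimum, replace each $\lambda_e$ by its essential supremum, and open each closed site or bond. Then multiply all $\lambda_e$, and divide all $\mu_x$, by $1+\varepsilon$.

Write $Q\prec Q'$ if $Q'$ is an environment law of the same type that dominates some $\varepsilon$-improvement of $Q$. Domination means stochastically larger $\lambda_e$, stochastically smaller $\mu_x$, and $p$ at least as large. Let $B(x,n)$ be the sup-norm ball, and $B_n=B(0,n)$.

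**Theorem 1.** *Suppose that $Q$ survives and $Q\prec Q'$. There are $c>0$ and $K_0<\infty$ such that the following hold for $Q'$-almost every environment.*

**(a) Linear growth.** *For finite $A$, almost surely on survival, for all large $t$, every point of $B_{ct}$ is within distance $(\log t)^2$ of $\xi^A_t$.*

**(b) Complete convergence.** *For finite $A$, with $\bar\nu$ the upper invariant measure,*
$$\xi_t^A\Rightarrow P(\xi^A\text{ dies})\,\delta_\emptyset+P(\xi^A\text{ survives})\,\bar\nu .$$

**(c) Slab survival.** *The process restricted to $\mathbb Z_+^2\times[0,K_0]^{d-2}$ survives from some finite set with positive probability.*

**Corollary 2.** *Conclusions (a)–(c) hold in each of the following cases.*

1. *The model of [BDS], with infection rate $1$ and two recovery rates, at every interior point of the survival region. The parameters are the two rates and their frequency.*
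2. *The contact process with rate $\lambda$ on a site or bond percolation cluster, for $p>p_c$ and $\lambda>\lambda_c(p-)$. This covers all $\lambda>\lambda_c(p)$ unless $p$ is one of the at most countably many jumps of the monotone function $\lambda_c$.*
3. *Infection rates $\lambda\lambda_e$ with any $\lambda>\lambda_c$, if $p=1$ and the supports of $\lambda_e$ and $\mu_x$ are intervals or points.*

*Proof.* Multiplying all rates by a constant only rescales time. Cases 1 and 2 follow at once. For case 3, suppose $X$ has support $[a,b]\subset(0,\infty)$ and $\kappa>1$. By compactness, some $\varepsilon>0$ satisfies $P(\kappa X\ge x)\ge\min\{1,P(X\ge x)+\varepsilon\}$ for all $x\le b$. Apply this to $\lambda_e$ and $1/\mu_x$. ∎

Case 1 is the conjectured absence of an intermediate phase. Part (c) identifies the whole-space and half-space critical values in case 3, and at the continuity points in case 2.

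We do not treat the boundary of the survival region, and we do not prove the shape theorem also conjectured in [BDS]. The proof uses symmetry of the infection rates, so it does not cover the degree-normalised rates of [BLZ].

### Outline

The main tool is Lemma 3. It says that a cluster which is unlikely to visit any given place remains so after conditioning on distant randomness. From it we deduce two facts:

- A typical site is reinfected at time $t$ with probability $t^{-o(1)}$ (Section 4).
- A permanent source infects a prescribed distant site with inverse polylogarithmic probability (Section 5).

These estimates concern *deterministic* sites, so they can be combined without an annealed Markov property. Sections 6 and 7 turn them into a block condition.

## 2. Preliminaries

### Reduction to two parameters

Round $\lambda_e$ up and $\mu_x$ down to fine geometric grids anchored at their best values. The resulting finite-valued law survives, with annealed probability $\theta>0$ say. Encode each environment variable by finitely many independent nondegenerate bits, its rank being the number of leading ones.

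Let $\mathbf P_s$ be the law of the bits with all their parameters raised by $s$. The process *at level $\sigma$* has infection rates $e^\sigma\lambda_e$ and recovery rates $e^{-\sigma}\mu_x$. Its quenched law is $P_\sigma$ and its annealed law is $\mathbb P_{s,\sigma}$.

If the grids are fine enough, we can fix a small $\varepsilon>0$ such that **the model with $(s,\sigma)=(2\varepsilon,9\varepsilon)$ is dominated by $Q'$**. Until Section 8 we use only this family. Constants $c,C$ may depend on $d,Q,Q',\varepsilon$, but not on the realised environment.

We use the graphical representation. Arrows and recovery marks carry uniform labels, and are active when the label is below the local rate. The Poisson processes are therefore independent of the bits. "Increasing" means increasing in bits and arrows, and decreasing in recovery marks.

### Elementary facts

For space-time sets, $X\to Y$ means that an infection path joins them. Abbreviate $A\times\{0\}\to B\times\{\tau\}$ to $A\to_\tau B$, and put $p_\tau(x,y)=P(x\to_\tau y)$. "In $\Lambda$" means that paths stay in $\Lambda$.

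Time reversal and the Markov property give
$$p_\tau(x,y)=p_\tau(y,x),\qquad p_{\tau+\tau'}(x,z)\ge p_\tau(x,y)\,p_{\tau'}(y,z).\tag{1}$$
Rescaling time gives
$$P_{\sigma+\varepsilon}(A\to_{\tau'}B)\ge P_\sigma(A\to_\tau B)\qquad\text{if } e^{-\varepsilon}\le\tau'/\tau\le e^{\varepsilon}.\tag{2}$$
An infected site stays infected for a unit of time with probability at least $c$. Hence
$$P(A\times\{0\}\to y\times[\tau-1,\tau])\le C\,P(A\to_\tau y).\tag{3}$$
For $n\ge C\tau$, the infection from a site travels distance $n$ by time $\tau$ with probability at most $e^{-n}$. If an open path of length $n$ joins $x$ and $y$, then $p_n(x,y)\ge e^{-Cn}$.

Call a site *$\rho$-long* if an open path joins it to distance $\rho$. We use the following property of supercritical percolation. See [AP] and [Gr, §8.4], and [DRS] for chemical distances in the site case.

**(R)** For fixed $a,k>0$, with probability $1-O(n^{-k})$, any two $n^a$-long sites $x,y\in B_n$ are joined by an open path of length at most $C(|x-y|+n^a)$.

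Survival forces $p\ge p_c$, so (R) holds under $\mathbf P_{2\varepsilon}$ and under $Q'$.

### Influence inequalities

Group the randomness of a bounded space-time region into independent variables. Let $\operatorname{Var}_i$ denote the variance in variable $i$ given the others. Suppose $P_\alpha$ raises the level, and the parameters of any bits, by $\alpha$ on a set $W$ of variables. The Poincaré inequality and Russo's formula (see [LP, Chs. 18–19] for Poisson processes) give, for increasing $E$,
$$\sum_{i\in W}E_\alpha\operatorname{Var}_i(1_E)\le\frac{d}{d\alpha}P_\alpha(E).\tag{4}$$

Let $f,g$ be $\{0,1\}$-valued, and suppose an algorithm computing $f$ reveals variable $i$ with probability $\mathrm{rev}_i$. The two-function OSSS inequality [OSSS], valid on any product space, states that
$$\operatorname{Cov}(f,g)\le2\sum_i \mathrm{rev}_i\,E\operatorname{Var}_i(g).\tag{5}$$
Deriving differential inequalities from (5) is an idea of [DRT]; see also [Hu].

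For an increasing event $E$ of finitely many independent bits with parameters in $[c,1-c]$, let $\mathrm{Inf}_i$ be the probability that bit $i$ is pivotal. Then [BKKKL, Ta]
$$\sum_i\mathrm{Inf}_i\ge c\,P(E)(1-P(E))\log\frac1{2\max_i\mathrm{Inf}_i}.\tag{6}$$

**Lemma 3.** *Let $P_\alpha$, $0\le\alpha\le\varepsilon'$, be as in (4), and let $f$ be increasing and $\{0,1\}$-valued. Suppose that for every $\alpha$ we have $E_\alpha f\le\eta$, and that an algorithm computing $f$ reveals each variable of $W$ with probability at most $\eta$. Then, for $a\ge2\eta$,*
$$P_0\big(E[f\mid W]\ge a\big)\le\exp(-\varepsilon'a/4\eta).$$

*Proof.* The event $F=\{E[f\mid W]\ge a\}$ is increasing and does not depend on $\alpha$. By (5) and (4),
$$(a-\eta)P_\alpha(F)\le\operatorname{Cov}_\alpha(f,1_F)\le2\eta\,\frac d{d\alpha}P_\alpha(F).$$
Integrate, and use $P_{\varepsilon'}(F)\le 1$. ∎

## 3. Sharp thresholds

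The next lemma uses (6) to make a connection likely, in the spirit of [DKT, EH].

**Lemma 4.** *Let $P_\alpha$ raise the parameters of a family of independent bits by $\alpha$, all parameters staying in $[c,1-c]$. Let $S$ be a measure-preserving shift of the bits with infinite orbits. Let $E$ be increasing and depend on finitely many bits, and put $E_n=\bigcup_{j=0}^nS^jE$. For $n\geq C$,*
$$1-P_\alpha(E_n)\le n^{-c\alpha}/P_0(E).$$

*Proof.* Assume $0<P_0(E)<1$ and put $J=\lfloor n^{1/3}\rfloor$. At each parameter value, all but at most $J^2$ of the indices $k\le n$ satisfy $P(E_{k+J})-P(E_k)\le1/J$.

For such $k$ and $1\le j\le J$, we have $P(E_k\triangle S^jE_k)\le2/J$. Therefore
$$\mathrm{Inf}_i(E_k)=\mathrm{Inf}_{S^ji}(S^jE_k)\le\mathrm{Inf}_{S^ji}(E_k)+C/J.$$
Average over $j$. Either the total influence exceeds $\sqrt J$, or every influence is at most $C/\sqrt J$. In both cases, using (6) in the second, the log-odds of $E_k$ have derivative at least $c\log n$.

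The average over $k$ of these log-odds therefore grows by at least $c\alpha\log n$. Since $E\subset E_k\subset E_n$, the lemma follows. ∎

Inequality (6) fails for general Poisson events, so we compare the contact process with a discrete model. Fix an environment, a finite $\Lambda$, and a time step $h$. For a self-avoiding open path $\gamma$ in $\Lambda$ with $n$ edges, put
$$w_\sigma(\gamma)=\frac{(he^\sigma)^n}{n!}\prod_{e\in\gamma}\lambda_e .$$
Let $W_\sigma(x,y)$ be the sum of $w_\sigma(\gamma)$ over such paths from $x$ to $y$.

The *discrete model* has independent edges $(x,kh)\to(y,(k+1)h)$. Such an edge is closed with probability $he^{-\sigma}\mu_x$ if $x=y$, and with probability $e^{-W_\sigma(x,y)}$ otherwise.

**Lemma 5.** *Let $h$ be small, $0\le\sigma\le1$, and let $X,Y\subset\Lambda\times h\mathbb Z$ be finite. The probability of $X\to Y$ in either model at level $\sigma$ is at most its probability in the other at level $\sigma+Ch$.*

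*Proof.* Replace the time steps one at a time. Given the other steps, the event is either certain or has the form $A\to_hB$ in the remaining step. So it suffices to treat one step.

Let $Z=A\cap B$. Let $\mathcal M$ be the set of self-avoiding open paths from $A\setminus B$ to $B\setminus A$ with interior outside $A\cup B$. Put
$$\Phi_\sigma=\sum_{x\in Z}\log\frac{e^\sigma}{h\mu_x}+\sum_{\gamma\in\mathcal M}w_\sigma(\gamma).$$
We show that in both models
$$\Phi_{\sigma-Ch}\le-\log P_\sigma(A\not\to_hB)\le\Phi_{\sigma+Ch}.$$

*Discrete model.* The lower bound is immediate. For the upper bound, note that $w(\gamma\gamma')\le w(\gamma)w(\gamma')$, and that the paths from a given site have total weight at most $e^{Ch}$. So the nontrivial paths meeting $Z$ weigh at most $Ch|Z|$. Every other path from $A$ to $B$ contains a path of $\mathcal M$, so these weigh at most $e^{Ch}\sum_{\mathcal M}w_\sigma$.

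*Contact process, upper bound.* There is no connection if both of the following hold:

- each $x\in Z$ has a recovery mark and no incident arrow;
- no $\gamma\in\mathcal M$ carries arrows in increasing time order.

These events are independent. The first has probability at least $\prod_Z h\mu_xe^{-\sigma-Ch}$. By Harris' inequality, the second has probability at least $\prod_{\mathcal M}(1-w_\sigma(\gamma))$.

*Contact process, lower bound.* We adapt an argument of Janson [Ja]. Let $M$ count the $\gamma\in\mathcal M$ that carry arrows in increasing order and no recovery mark. Non-connection requires $M=0$ and, independently, a recovery mark at each $x\in Z$.

Let $J_\gamma$ be the event that $\gamma$ carries one forward arrow per edge, in increasing order, and that no other mark or arrow touches $\gamma$. Then $P(J_\gamma)\ge w_{\sigma-Ch}(\gamma)$. On $J_\gamma$ we have $M=1+M_\gamma$, where $M_\gamma$ counts only paths disjoint from $\gamma$. The variable $M_\gamma$ is independent of $J_\gamma$, and $M_\gamma\le M$. Hence
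$$-\frac d{dv}Ee^{-vM}=E[Me^{-vM}]\ge e^{-v}\sum_\gamma P(J_\gamma)\,Ee^{-vM}.$$
Integrating over $v\geq0$ gives $P(M=0)\le\exp(-\sum_\gamma P(J_\gamma))$. ∎

**Lemma 6.** *Let $t$ be large, $L=\log t$, $|\Lambda|\le t^{3d}$, $1\le\tau\le t^2$ and $0\le\sigma\le8\varepsilon$. The following hold in $\Lambda$, in every environment.*

*(i) If $t^{-10d}\le P_\sigma(A\to_\tau B)\le e^{-a}$ with $a\ge(\log L)^2$, then*
$$P_{\sigma+\varepsilon}(A\to_\tau B)\ge e^{ca/\log L}\,P_\sigma(A\to_\tau B).$$

*(ii) If $P_\sigma(x\to_\tau y)\ge e^{-L^{0.95}}$ and $g=t^{1/(10d)}$, then*
$$P_{\sigma+\varepsilon}\big(x\times[0,g]\to y\times[\tau,\tau+g]\big)\ge1-e^{-L^{0.95}}.$$

*Proof.* Choose $h\in[h_0/2,h_0]$ dividing $\tau$, where $h_0$ is a small constant. Pass to the discrete model at level $\sigma+\varepsilon/3$. Delete the edges whose probability is below $t^{-20d}$. This at most halves the probability in either hypothesis.

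Consider a remaining edge with $x\ne y$. Let $\pi$ be its probability, and $n$ the open-path distance from $x$ to $y$ in $\Lambda$. Then $(ch/n)^n\le\pi\le e^{-n}$. Thus $n\le CL$ and $\log(1/\pi)\le Cn\log L$. Raising the level by $\varepsilon/3$ multiplies $\pi$ by at least $e^{cn}$.

Represent this edge by $\lceil\log(1/\pi)\rceil$ identically distributed bits in series. Represent an edge with $x=y$ by one bit. All parameters then lie in $[c,1-c]$. For a small constant $c'$, raising each parameter by $\alpha=c'/\log L$ is dominated by raising the level by $\varepsilon/3$. A last increase of $\varepsilon/3$ returns us to the contact process.

For (i), every influence is at most $C$ times the probability of the event. While that probability is below $e^{-a/2}$, its logarithmic derivative is at least $ca$ by (6). This gives (i).

For (ii), apply Lemma 4 to the time shift with $n=\lfloor g/h\rfloor$. The failure probability is at most $2\exp(L^{0.95}-cL/\log L)$. ∎

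## 4. Typical sites are reinfected

**Proposition 7.** *There are arbitrarily large $t$ such that, with $\mathbf P_0$-probability at least $(\log t)^{-2}$,*
$$P_{5\varepsilon}(0\to_t0)\ge\exp\big(-2(\log t)^{0.9}\big).$$

*Proof.* Let $n$ be a large integer. Put $L=\log n$, $\Delta=\lceil e^{L^{0.8}}\rceil$ and $a(\tau)=(\log\tau)^{0.9}$.

Call $u$ *viable* if its quenched survival probability at level $0$ is at least $\theta/2$. This has probability at least $\theta/2$. Call $u$ *diffuse* if
$$P_{4\varepsilon}(u\to_\tau y)\le e^{-a(\tau)}\quad\text{for all } y\text{ and all }\tau\in[\Delta,n^2].$$

It suffices to show that $\mathbf P_0(0\text{ is viable and diffuse})<\theta/4$. Indeed, $0$ is then not diffuse with probability at least $\theta/4$. Cover $[\Delta,n^2]$ by $O(L)$ intervals $[e^{-\varepsilon}\tau,\tau]$. By (2), for one such $\tau$, with probability at least $c/L$ some $y$ satisfies $P_{5\varepsilon}(0\to_\tau y)\ge e^{-a(\tau)}$. Take $t=2\tau$ and use (1).

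Suppose instead that this probability is at least $\theta/4$. Fix an environment in which the set $U$ of viable diffuse sites of $B_{n^2}$ has density at least $\theta/4$. From now on all paths stay in $\Lambda=B_{2n^2}$.

**Step 1: return to a dense set.** *If $U'\subset U$ and $|U'|\ge|\Lambda|/\Delta$, there are $\tau\in[\Delta,2n]$ and $U''\subset U'$ with $|U''|\ge|U'|/L^2$ such that*
$$P_{2\varepsilon}(u\to_\tau U')\ge\exp(-(\log\tau)^{0.85})\qquad(u\in U'').\tag{7}$$

For integers $\Delta<k\le n$, call the slot $y\times[k-1,k]$ *heavy* if $P_\varepsilon(U'\to_ky)\ge\eta_k$. Here $\eta_k=L^{-4}$ for $k<n$, and $\eta_n=\Delta^{-4d}$. Call an infection path *light* if it avoids heavy slots and stays within distance $\Delta^2$ of its start until time $\Delta$.

Let $f_v$ indicate a light path from $U'\times\{0\}$ to $(v,n)$. At levels up to $\varepsilon$, we have $Ef_v\le\Delta^{-4d}$. Let $W$ be the marks after time $\Delta$, grouped by slot, each arrow belonging to its tail. Exploring light paths forward reveals a slot only if it is visited and is not heavy. By (3), this has probability at most $CL^{-4}$.

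By Lemma 3, at level $0$ the variable $g_v=E[f_v\mid W]$ is below $1/2$ except with probability $e^{-cL^4}$.

Split $U'$ into $C\Delta^{2d}$ classes, within each of which the balls $B(u,\Delta^2)$ are disjoint. Given $W$, the events "there is a light path from $(u,0)$ to $(v,n)$" are independent within a class. If $g_v<1/2$, their conditional probabilities over the class therefore sum to at most $-\log(1-g_v)\le2g_v$. Summing over classes and over $v$,
$$\sum_{u\in U'}P_0(u\text{ has a light path to time }n)\le|\Lambda|\big(C\Delta^{-2d}+|\Lambda|e^{-cL^4}\big)=o(|U'|).$$
By viability and the speed bound, at least half of the sites $u\in U'$ infect a heavy slot with probability at least $\theta/4$.

Cover the indices $k<n$ by $O(L)$ ranges $[\kappa,e^{\varepsilon/4}\kappa]$ with $\Delta\le\kappa<n$. Treat $k=\kappa=n$ as a separate range. For one range, at least $c|U'|/L$ sites $u$ infect a heavy slot of that range with probability at least $c/L$.

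After the first such visit, the site $y$ stays infected until time $k$ with probability at least $c$. By time reversal and (2), $P_{2\varepsilon}(y\to_{2\kappa-k}U')\ge\eta_k$. So $P_{2\varepsilon}(u\to_{2\kappa}U')$ is at least $cL^{-5}$ if $\kappa<n$, and at least $c\Delta^{-4d}/L$ if $\kappa=n$. Both bounds imply (7) with $\tau=2\kappa$.

**Step 2: repeated returns force too much growth.** Apply Step 1 successively $J=\lceil\sqrt L\rceil$ times. This is possible because $L^{2J}=o(\Delta)$. We obtain sets $U=U_0\supset\dots\supset U_J\neq\emptyset$ and times $\tau_j$ such that (7) holds from each $u\in U_{j+1}$ to $U_j$ at time $\tau_j$. Put
$$T_j=\tau_0+\dots+\tau_{j-1},\qquad \chi_j=\min_{u\in U_j}E_{3\varepsilon}|\xi^u_{T_j}|.$$
Then $T_J\le n^2$ and $\chi_0=1$. We show inductively that $\chi_{j+1}\ge e^{L^{0.68}}\chi_j$.

Fix $u\in U_{j+1}$ and write $a=a(\tau_j)$. Use level $2\varepsilon$ before time $\tau_j$ and level $3\varepsilon$ afterwards. Let $W$ be the marks in $[\tau_j,T_{j+1}]$, and now put
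$$g_v=P(u\to_{T_{j+1}}v\mid W).$$
The Markov property and (7) give
$$\sum_vEg_v\ge\exp(-(\log\tau_j)^{0.85})\,\chi_j .$$

Since $u$ is diffuse, forward exploration reveals each slot of $W$ with probability at most $Ce^{-a}$, even at level $4\varepsilon$. Lemma 3 gives
$$P(g_v\ge e^{-a/2})\le\exp(-ce^{a/2})\le n^{-10d}.$$
So at least half of $\sum_vEg_v$ comes from values $g_v\in[n^{-10d},e^{-a/2}]$.

Given $W$, the number $g_v$ equals $P_{2\varepsilon}(u\to_{\tau_j}B)$ for a fixed set $B$. By Lemma 6(i), raising the level before $\tau_j$ to $3\varepsilon$ multiplies each of these values by at least $e^{ca/\log L}$. Since $\log\tau_j\ge L^{0.8}$,
$$\chi_{j+1}\ge\tfrac12\exp\Big(\frac{c(\log\tau_j)^{0.9}}{\log L}-(\log\tau_j)^{0.85}\Big)\chi_j\ge e^{L^{0.68}}\chi_j .$$
Thus $\chi_J\ge e^{L^{1.18}}>|\Lambda|$, which is impossible. ∎

## 5. Typical distant sites communicate

Given $t$, write $x\leadsto y$ for $x\times[0,t]\to y\times[0,t]$. Let $\varrho_\sigma(\ell,t)$ be the $\mathbb P_{0,\sigma}$-probability that the infection from $(0,0)$ reaches distance $\ell$ by time $t$. The next statement is uniform in $t$.

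**Proposition 8.** *Let $N$ be a large integer, $N^3\le\ell\le e^{2N}$, and $\varrho_\sigma(\ell,t)\ge e^{-N}$. Then some $v\in B_{2\ell}$ with $v_1\ge\ell/(2N^2)$ satisfies*
$$\mathbb P_{\varepsilon,\sigma+\varepsilon}(0\leadsto v\text{ in }B_{2\ell})\ge N^{-5}.$$

*Proof.* Work in $B_\ell$, and write $\mathbb P_\alpha=\mathbb P_{\alpha,\sigma+\alpha}$. By symmetry and a union bound, there is $z$ with $z_1=\ell$ such that $f=1\{0\leadsto z\}$ satisfies $\mathbb E_0f\ge e^{-CN}$.

Put $b=\lfloor\ell/N^2\rfloor$. If the conclusion fails, the lattice symmetries give
$$\mathbb P_\varepsilon(x\leadsto y)\le N^{-5}\quad\text{whenever }|x_1-y_1|\ge b-1.\tag{8}$$

Use one variable for each site $x$. It contains all bits and marks of $x$ and of the edges $\{x,x+e_i\}$. Exploring a forward or backward cluster reveals this variable only if $x$ or a neighbour of $x$ is reached.

Fix $\alpha\le\varepsilon/2$ and $0\le j<N^2-1$. Define
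$$M_j=\{x:jb<x_1\le(j+1)b\},\qquad W_j=\{x:x_1>(j+1)b\}.$$
For $x_1\le jb+1$, put $g_x=\mathbb P_\alpha(x\leadsto z\mid W_j)$. By (8), forward exploration from $x\times[0,t]$ reveals each variable of $W_j$ with probability at most $CN^{-5}$.

By Lemma 3 and a union bound, all these $g_x$ are at most $N^{-2}$, outside an event of probability $|B_\ell|e^{-cN^3}\le\frac12\mathbb E_\alpha f$.

Condition on a configuration of $W_j$ outside that event. Now compute $f$ by exploring *backward* from $z\times[0,t]$. A variable with $x_1\le jb$ is revealed with conditional probability at most $CN^{-2}$. So (5) gives
$$\tfrac12g_0\le g_0(1-g_0)\le CN^{-2}\sum_x\mathbb E_\alpha[\operatorname{Var}_xf\mid W_j]+2\sum_{x\in M_j}\mathbb E_\alpha[\operatorname{Var}_xf\mid W_j].$$
Take expectations and average over $j$. The sets $M_j$ are disjoint, so (4) yields
$$\mathbb E_\alpha f\le CN^{-2}\frac d{d\alpha}\mathbb E_\alpha f .$$
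Hence $\mathbb E_{\varepsilon/2}f\ge e^{cN^2-CN}>1$, a contradiction. ∎

## 6. A lattice of linked sites

Call the model *slow* if, for some $a>0$, we have $\varrho_0(\ell,e^{\ell^a})<\theta/2$ for infinitely many $\ell$. Call it *fast* otherwise. We treat both cases.

At level $0$, define
$$\beta(x,y)=\inf_{\tau\ge0}\big[\log(1+\tau)-\log p_\tau(x,y)\big].$$
By (1), $\beta$ is symmetric and satisfies the triangle inequality. It is at most $C$ times the open-path distance. Let $S_r=\{2je_1:0\le j\le r\}$.

**Lemma 9.** *For large $r$, with $\mathbf P_{2\varepsilon}$-probability at least $1-1/r$, any two $r$-long sites $x,y\in S_r$ satisfy $\beta(x,y)\le Cr$ in $B_{r^2}$. In the fast case, $Cr$ can be replaced by $r^a$, for any fixed $a\in(0,1)$.*

*Proof.* The first claim follows from (R). For the second, put $b=\lceil r^{a/3}\rceil$. Until the last paragraph we work in $B_{4r}$.

*A polynomial lower bound.* For $n\le r$ we have $\varrho_0(n,e^b)\ge\theta/2$. By (3), symmetry and union bounds, some $v$ with $v_1=n$ satisfies $\mathbf P_0(\beta(0,v)\le3b\text{ in }B_n)\ge r^{-C}$. Reflect in the hyperplane $\{x_1=n\}$ and apply Harris' inequality, as in [Ce]. For all $x,y\in S_r$, the increasing event $E=\{\beta(x,y)\le6b\}$ then satisfies $\mathbf P_0(E)\ge r^{-C}$.

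*Few bits are missing.* For an increasing event $F$, let $H_F$ be the least number of bits that must be switched on for $F$ to occur. The sum of the bits plus $H_F$ is increasing, so Harris' inequality gives $\frac d{ds}\log\mathbf P_s(F)\ge4\mathbf E_sH_F$ (compare [Gr, Ch. 2]). Taking $F=\{H_E\le jb\}$, we obtain
$$\mathbf P_{s+s'}(H_E>(j+1)b)\le\frac{-\log\mathbf P_s(H_E\le jb)}{4bs'}.$$
Iterate $J$ times with $s'=2\varepsilon/J$, where $J=J(a)$ is a large constant. This gives $\mathbf P_{2\varepsilon}(H_E>Jb)\le r^{-4}$. So we may assume that $H_E\le Jb$ for all pairs $x,y$, and that (R) holds for the $b$-long sites of $B_{4r}$.

*Bypassing the missing bits.* Fix $r$-long $x,y\in S_r$. After switching on at most $Jb$ bits, $p_\tau(x,y)\ge e^{-7b}$ for some $\tau\le e^{7b}$. Let $Z$ consist of $x$, $y$ and the sites whose recovery rate or incident edges were changed. Then $|Z|\le Cb$. Join $z,z'\in Z$ if $|z-z'|\le b$, or if $\beta(z,z')\le30b$ in the original environment.

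We claim that this graph connects $x$ to $y$. If not, an infection path from $x$ to $y$ in the modified environment makes consecutive visits to $Z$ at some unjoined pair. Between those visits it uses only unchanged rates. By (3) and its time reversal, this has probability at most $C|Z|^2(2+\tau)^3e^{-30b}<e^{-7b}$, a contradiction.

Follow a simple path from $x$ to $y$ in this graph. Each step longer than $b$ costs at most $30b$ and has $b$-long endpoints. The runs of shorter steps have total length at most $Cb^2$, and each run joins two $b$-long sites. Replace each run by an open path using (R). Then $\beta(x,y)\le Cb^2\le r^a$. ∎

### Choice of scales

Write $L=\log t$ and $\eta=\exp(-3L^{0.9})$. There is a sequence of triples $(t,\ell,N)$, with $N\to\infty$, along which the following hold eventually for every fixed $k$.

- **(S1)** $N\le L+1$ and $N^k\le\ell\le\min(Ct,e^{2N})$.
- **(S2)** $\varrho_{5\varepsilon}(\ell,t)\ge e^{-N}$.
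- **(S3)** With $\mathbf P_0$-probability at least $N^{-3}$, we have $P_{5\varepsilon}(0\to_t0\text{ in }B_\ell)\ge\eta$.
- **(S4)** For $r=N^k$, the bound in Lemma 9 can be taken to be $L^{0.9}$.

*Slow case.* Take a large $\ell$ as in the definition, and $N=\lceil\log\ell\rceil$. Since $\varrho_0(\ell,\infty)\ge\theta$, there is $t>e^{\ell^a}$ with $\varrho_0(\ell,t)=\theta/2$.

The process then survives inside $B_\ell$ until time $t$ with annealed probability at least $\theta/2$. So, with probability at least $\theta/4$, some $y$ has $p_{t/2}(0,y)\ge\theta/(4|B_\ell|)$ in $B_\ell$. Now (1) gives (S3). The other properties follow from $L\ge\ell^a$.

*Fast case.* Take $t$ from Proposition 7, and $N=\lceil L\rceil$. Let $\ell$ be the largest integer with $\varrho_{5\varepsilon}(\ell,t)\ge1/t$. Then (S2) holds. Fastness and the speed bound give (S1).

The quenched probability of leaving $B_\ell$ by time $t$ exceeds $t^{-1/2}$ with probability at most $t^{-1/2}$. So Proposition 7 gives (S3). Lemma 9 with $a<0.9/k$ gives (S4).

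**Proposition 10.** *Along this sequence there are an integer $m\in[\ell/N^2,4\ell]$ and a time $t_1\in[t,Ct]$ with the following property. For $z\in\mathbb Z^d$ put $D_z=B(mz,20\ell)$. There are sites $u_z\in B(mz,m/4)$, determined by the environment in $D_z$, such that each nearest-neighbour pair $z,z'$ is linked with $\mathbf P_{2\varepsilon}$-probability at least $1-N^{-5d}$. Here "linked" means that*
$$P_{7\varepsilon}(u_z\to_\tau u_{z'}\text{ in }D_z\cap D_{z'})\ge e^{-L^{0.95}}\quad\text{whenever }|\tau-t_1|\le t^{0.9}.\tag{9}$$

*Proof.* Take $v$ from Proposition 8 with $\sigma=5\varepsilon$. With $\mathbf P_\varepsilon$-probability at least $N^{-6}$,
$$P_{6\varepsilon}(0\leadsto v\text{ in }B_{2\ell})\ge N^{-6}.$$
Suppose this holds, and that the event in (S3) holds around both $0$ and $v$. Put $k=\lceil1/\varepsilon\rceil$ and work at level $6\varepsilon$. By (1) and (2), both $p_\tau(0,0)$ and $p_\tau(v,v)$ are at least $\eta^k$ for all $\tau\in[kt,(k+1)t]$.

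The strong Markov property at the first infection of $v$ gives
$$P\big(0\times[0,t]\to(v,(k+1)t)\big)\ge N^{-6}\eta^k.$$
Reverse time, and repeat this argument at the first infection of $0$. We get $p_{(2k+1)t}(0,v)\ge N^{-6}\eta^{2k}$.

Put $m=2v_1$ and $t_1=2(2k+1)t$. Reflect in $\{x_1=v_1\}$, apply Harris' inequality to the five environment events involved, and permute coordinates. For each $i$, the increasing event
$$E^i=\{P_{6\varepsilon}(0\to_{t_1}me_i\text{ in }B_{6\ell})\ge\eta^C\}$$
satisfies $\mathbf P_\varepsilon(E^i)\ge N^{-21}$.

Let $r=N^{C_1}$, with $C_1$ a large integer. By Lemma 4, some translate of $E^i$ by a point of $mz+S_r$ occurs, except with $\mathbf P_{2\varepsilon}$-probability $N^{21}r^{-c}$. Its two endpoints are $r$-long sites of $mz+S_r$ and $m(z+e_i)+S_r$.

Let $u_z$ be the first $r$-long site of $mz+S_r$, or $mz$ if there is none. By Lemma 9 and (S4), except with probability $2/r$, the two endpoints are within $\beta$-distance $L^{0.9}$ of $u_z$ and $u_{z+e_i}$ respectively.

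Concatenating gives a connection of probability at least $\eta^C$ and duration $t_1+t^{o(1)}$. Now (2) gives (9). Choose $C_1$ so that $N^{21}r^{-c}+2/r\le N^{-5d}$. ∎

## 7. The block condition

Put $\zeta_0=e^{-L^{0.95}}$, $\zeta_1=\zeta_0^{1/3}$, $g=t^{1/(10d)}$ and $n=\lfloor t^{0.8}\rfloor$. Let $I_1,\dots,I_n$ be consecutive intervals of length $g$, the last ending at $t_1$. For linked $z,z'$ and all $j,k$, Lemma 6(ii) gives
$$P_{8\varepsilon}\big(u_z\times I_k\to u_{z'}\times(I_j+t_1)\text{ in }D_z\cap D_{z'}\big)\ge1-\zeta_0.\tag{10}$$

Call a set $A$ *$z$-strong* if, with probability at least $1-\zeta_1$, the process in $D_z$ at level $8\varepsilon$ started from $A\cap D_z$ occupies $u_z$ at some time in each of at least $0.9n$ of the intervals $I_k$. Supersets of strong sets are strong.

**Lemma 11.** *Let $z,z'$ be linked and let $A$ be $z$-strong. Run the process from $A\cap D$ in $D=D_z\cup D_{z'}$ at level $9\varepsilon$. Then $\xi_{t_1}$ is $z'$-strong with probability at least $1-2\zeta_1$.*

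*Proof.* First let $\tau\in[g,3g]$. By (9) and the speed bound, some $y$ has $p_{\tau/2}(u_z,y)\ge c\zeta_0g^{-d}$. So (1) gives, in $D$ and at any level at least $7\varepsilon$,
$$p_\tau(u_z,u_z)\ge q:=t^{-0.3}\qquad(g\le\tau\le3g).\tag{11}$$

During $[0,t_1]$, use the domain $D$ and a level $\sigma\in[8\varepsilon,9\varepsilon]$. Afterwards use $D_{z'}$ and level $8\varepsilon$. Define three events:

- $F$: $A\times\{0\}\to u_z\times I_k$ for at least $0.9n$ indices $k$;
- $G_j$: $u_z\times I_k\to u_{z'}\times(I_j+t_1)$ for at least $0.9n$ indices $k$;
- $H_j$: $A\times\{0\}\to u_{z'}\times(I_j+t_1)$.

Then $P(F^c)\le\zeta_1$, and $P(G_j^c)\le10\zeta_0$ by (10).

Fix $j$, and group the intervals into disjoint consecutive triples. Call a triple *useful* if $A$ infects $u_z$ during its first interval, and $u_z$ connects to the target of $H_j$ from its third. On $F\cap G_j$, at least $n/10$ triples are useful.

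Fix a triple and condition on the marks outside its time span. Let $\pi$ be the conditional probability of $H_j$, and $\pi'$ that of usefulness. The first forward visit to $u_z$ in the first interval is a stopping time. The last backward visit in the third interval is a stopping time for reversed time. The marks between them are fresh, so (11) gives $\pi\ge q\pi'$. Therefore
$$P(H_j^c,\text{ the triple is useful})\le E\min(1-\pi,\pi/q)\le\frac2q\,E[\pi(1-\pi)].$$
Summing over the triples and using (4),
$$\frac n{10}\,P(F\cap G_j\cap H_j^c)\le\frac2q\,\frac d{d\sigma}P(H_j).$$

Average over $j$ and integrate over $\sigma$. For some $\sigma$, the average of $P(F\cap G_j\cap H_j^c)$ is at most $20/(\varepsilon nq)\le\zeta_0$. For this $\sigma$, the average of $P(F\cap H_j^c)$ is at most $11\zeta_0$.

The event $F$ is determined by time $t_1$. If $\xi_{t_1}$ is not $z'$-strong, the conditional expected fraction of the events $H_j$ that fail is at least $\zeta_1/10$. Hence
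$$P(\xi_{t_1}\text{ is not }z'\text{-strong})\le\zeta_1+110\zeta_0/\zeta_1\le2\zeta_1.$$
By monotonicity the same bound holds at $\sigma=9\varepsilon$. ∎

**Proposition 12 (block condition).** *Take $(s,\sigma)=(2\varepsilon,9\varepsilon)$ and $\gamma>0$. There are arbitrarily large $K$, a time $T\geq1$, environment-dependent increasing families $\mathcal H_w$ of sets, and events "$w$ is good", for $w\in\mathbb Z^d$, with the following properties. Write $\Lambda_w=B(Kw,3K)$.*

1. *Goodness of $w$ depends only on the environment in $\Lambda_w$, and has probability at least $1-\gamma$.*
2. *If $w$ is good and $A\in\mathcal H_w$, then with probability at least $1-\gamma$ the process in $\Lambda_w$ started from $A\cap\Lambda_w$ lies at time $T$ in $\mathcal H_{w'}$ for all $\|w'-w\|_1\le1$.*
3. *If $w$ is good, there is an open connected set $\mathcal K_w\subset B(Kw,K)$ of diameter at least $\sqrt K$ that belongs to $\mathcal H_w$ and meets every member of $\mathcal H_w$.*

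*Proof.* Put $R=2\lceil20\ell/m\rceil\le CN^2$, $K=mR$ and $T=Rt_1$. Let $\mathcal H_w$ be the family of $Rw$-strong sets. Call $w$ good if all neighbouring pairs in $B(Rw,2R)$ are linked. This fails with probability at most $CR^dN^{-5d}\to0$.

Since $R$ is even, a walk of exactly $R$ steps leads from $Rw$ to $Rw'$, also when $w'=w$. Apply Lemma 11 along it. The total failure probability in item 2 is at most $CR\zeta_1\to0$.

For item 3, put $z=Rw$ and let $\mathcal K_w$ be the open component of $u_z$ in $D_z$. It contains $u_{z'}$ for each neighbour $z'$, so its diameter is at least $m/2\ge\sqrt K$. Every $z$-strong set meets it.

By (10), each $u_z\times I_j$ is reached in $D_z$ from $u_{z'}\times(I_1-t_1)$ with probability at least $1-\zeta_0$. Such a path lies in $\mathcal K_w$ at time $0$. Since $10\zeta_0\le\zeta_1$, Markov's inequality shows that $\mathcal K_w$ is $z$-strong. ∎

## 8. Proof of Theorem 1

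Couple the $Q'$-environment above that of Proposition 12, independently over sites and edges. By monotonicity, item 2 holds for the $Q'$-process.

Add to goodness the requirement that, in the $Q'$-environment, any two $(\sqrt K/2)$-long sites of $B(Kw,K)$ are joined by an open path of length at most $CK$. By (R), goodness still has probability close to $1$. Its range of dependence in $w$ does not depend on $\gamma$.

For small $\gamma$, the good blocks dominate an i.i.d. site percolation of density close to $1$ [LSS]. Let $G$ be the infinite cluster of that percolation; here we use $d\ge2$. Fix $o\in G$. By a Peierls argument and (R), almost surely:

- all components of $\mathbb Z^d\setminus G$ are finite;
- for large $k$, every point of $B_k$ is within distance $C\log k$ of $G$;
- for large $k$, every point of $G\cap B_k$ is joined to $o$ in $G$ by a path of length at most $Ck$.

Fix such an environment.

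### Comparison with oriented percolation

Call $w\in G$ *occupied at step $k$* if $\xi_{kT}\in\mathcal H_w$. Call $(w,k)$ *closed* if $w$ is occupied and the event of item 2 fails during $[kT,(k+1)T]$. Given the past, these events have probability at most $\gamma$ and bounded range of dependence.

Let $\varphi:\mathbb Z\to G$ be a walk that moves to a neighbour or pauses at each step, and uses each block at most $C$ times. By [LSS], applied layer by layer, the pairs $(i,k)$ with $(\varphi(i),k)$ not closed dominate independent oriented site percolation of density close to $1$. Occupation propagates along its open paths.

We use two standard facts about oriented percolation of high density.

- **(O1)** If $A,B\subset[-k/8,k/8]$ have the appropriate parities, then $A\times\{0\}$ connects to $B\times\{k\}$ except with probability $Ce^{-c\min(|A|,|B|)}$.
- **(O2)** With probability at least $1/2$, for all large $k$, the cluster of the origin contains at least $k^{1/3}$ points of $[-\sqrt k,\sqrt k]\times\{k\}$.

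Both follow from these results in [Du]. A set $A$ dies with probability at most $Ce^{-c|A|}$, and by duality the process started from all sites misses $B$ with probability at most $Ce^{-c|B|}$. The cluster of a point agrees with that process between its two edges. On survival, its edges have moved outward by $k/2$ at time $k$, except with probability $Ce^{-ck}$.

Suppose $\mathcal A,\mathcal B$ lie in a connected subset of $G$ with at most $k/100$ blocks. Let $\varphi$ go around a spanning tree of that subset, pausing once at every step, and continue along rays of $G$ at both ends. Then (O1) gives:

**(∗)** If $\mathcal A$ is occupied, then occupation propagates to some block of $\mathcal B$ in exactly $k$ steps, except with probability $Ce^{-c\min(|\mathcal A|,|\mathcal B|)}$.

### A surviving process occupies many blocks

Let $\mathcal E$ be the following event. For all large $k$, some connected subset of $G$ containing $o$, with at most $3\sqrt k$ blocks, has at least $k^{1/4}$ blocks occupied at step $k$. Applying (O2) along a ray shows that $\mathcal E$ has conditional probability at least $1/2$ whenever some block of $G$ is occupied.

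A process that survives from a finite set almost surely visits every site of some infinite self-avoiding open path. This path enters infinitely many cells $Kw+[0,K)^d$ with $w\in G$.

Whenever a site of the infinite open cluster in such a cell is infected, goodness and item 3 give a probability at least $\kappa$ that all of $\mathcal K_w$ is infected at the next-but-one multiple of $T$. Here $\kappa>0$ does not depend on $w$.

So, on survival, the conditional probability of $\mathcal E$ is at least $\kappa/2$ at arbitrarily late times. By Lévy's zero–one law, $\mathcal E$ holds almost surely on survival.

### Conclusion

**(a)** Let $c'$ be small and $k$ large. For each $w\in B_{c'k}$, choose a connected set $\mathcal B_w\subset G$ of $\lceil(\log k)^{3/2}\rceil$ blocks, within distance $C(\log k)^{3/2}$ of $w$.

Apply (∗) from the blocks provided by $\mathcal E$ at step $\lfloor k/2\rfloor$ to $\mathcal B_w$ at step $k$. The failure probabilities are summable over $w$ and $k$. So on $\mathcal E$, almost surely, occupation propagates to every $\mathcal B_w$ for all large $k$.

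In the last step of this propagation, the infection is present throughout $[(k-1)T,kT]$ in a box $\Lambda_{w'}$ with $w'$ in or adjacent to $\mathcal B_w$. This proves (a).

**(b)** By self-duality, it suffices to show for finite $A,B$ that
$$P(A\to_tB)\longrightarrow P(\xi^A\text{ survives})\,P(\xi^B\text{ survives}).$$
The upper bound follows from the independence of the two halves of $[0,t]$.

For the lower bound, put $k=\lfloor t/3T\rfloor-1$. Run the process from $A$ forward for time $kT$, and the dual process from $B\times\{t\}$ backward for time $kT$. They are independent. With probability tending to the product above, they provide sets $\mathcal A,\mathcal B$ of occupied blocks as in $\mathcal E$.

Split $\mathcal B$ into $\lfloor k^{1/8}\rfloor$ groups, each of at least that size. By (∗), with probability tending to $1$, the forward process occupies a block of every group at step $2k$.

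At each such block $w$, both processes meet $\mathcal K_w$. At least $ck^{1/8}$ of these sets $\mathcal K_w$ are disjoint. The remaining time lies in $[3T,6T]$, and during it each of these sets independently joins the two processes with probability bounded below. This proves (b).

**(c)** The good blocks almost surely contain a ray in $\{w:w_1,w_2\ge3,\ w_i=3\text{ for }i\ge3\}$. Start from $\mathcal K_w$ at its first block and apply (O2) along the ray. The construction uses only boxes contained in $\mathbb Z_+^2\times[0,6K]^{d-2}$. ∎
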